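\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\bO}{\overline{\mathcal O}}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sA}{\mathsf A}
\newcommand{\bA}{\mathbf A}
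\newcommand{\bQ}{\mathbf Q}
\newcommand{\IBL}{\mathrm{IBL}_\infty}
\newcommand{\dIBL}{\mathrm{dIBL}}
\newcommand{\ana}{\mathrm{ana}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\Bl}{\mathrm{Bl}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title[Torsion and homotopy invariance]{Chain-level equivariant string topology: torsion and homotopy invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Maurer--Cartan element which configuration space integrals attach to a closed oriented manifold is an oriented homotopy invariant up to gauge equivalence, in every dimension and for every fundamental group. The same follows for the twisted $\IBL$ structure. The main step identifies the one-loop term with a Reidemeister torsion. A four-dimensional example shows that the structure is not determined by the real homotopy type.
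\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented $n$-manifold. Chas and Sullivan~\cite{CS} defined a bracket and a cobracket on the equivariant homology of its free loop space. The bracket depends only on the oriented homotopy type of $M$~\cite{CKS}. The cobracket does not~\cite{Su}. Neither does its non-equivariant relative, the loop coproduct~\cite{Na}, whose behaviour under homotopy equivalences is governed by Whitehead torsion~\cite{NS,KP}.

\smallskip
{\bf Convention. }{\em Manifolds are smooth, closed, connected and oriented. We write $\Om$ for the de Rham complex of $M$ and $H$ for its cohomology.}
\smallskip

A chain-level theory was proposed by Cieliebak, Fukaya and Latschev~\cite{CFL}. The dual cyclic bar complex of $H$ is an involutive Lie bialgebra $\dIBL(H)$. A Maurer--Cartan element $\fm=\{\fm_{\ell,g}\}$ twists it into an $\IBL$ algebra $\dIBL^\fm(H)$, and gauge equivalent elements give homotopy equivalent twists. Cieliebak and Volkov constructed the element belonging to $M$; see also Naef and Willwacher~\cite{NW}.

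\begin{thm}[\cite{CV1}]\label{thm:CV}
Configuration space integrals over trivalent ribbon graphs define a Maurer--Cartan element $\fm^\ana$ in $\dIBL(H)$. Its gauge equivalence class does not depend on the choices made.
\end{thm}

For simply connected $M$ the twist induces the Chas--Sullivan operations on reduced homology~\cite{CV2}. The construction uses the smooth structure of $M$. Cieliebak, H\'ajek and Volkov showed that under a connectivity hypothesis the outcome is nevertheless homotopical.

\begin{thm}[\cite{CHV}]\label{thm:CHV}
If $H^1=H^2=0$, then $\dIBL^{\fm^\ana}(H)$ is $\IBL$ homotopy equivalent to the structure obtained from a simply connected differential Poincar\'e duality model of $\Om$. On this class of manifolds it is invariant under orientation preserving homotopy equivalences.
\end{thm}

The hypothesis $H^2=0$ enters through a uniqueness theorem for Poincar\'e duality models. H\'ajek has removed it from that theorem, in odd dimensions in~\cite{Ha1} and recently in even dimensions in~\cite{Ha2}. The hypothesis $H^1=0$ is of a different nature. It makes all graphs with loops vanish, so that $\fm^\ana$ is given by homotopy transfer. Without it there is a one-loop term, which contributes to the cobracket and need not be preserved by equivalences of de Rham algebras~\cite{NW}. Naef~\cite{Na} suggested that this term should be an expansion of Reidemeister torsion, in analogy with the cellular field theory of~\cite{CMR}.

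\medskip
{\bf Results of this paper. }
Our main result removes both hypotheses from the invariance statement, and strengthens its conclusion to gauge equivalence.

\begin{thm}\label{thm:main}
Let $f\colon M\to M'$ be an orientation preserving homotopy equivalence, and identify the cohomologies of $M$ and $M'$ by $f^*$. Then the analytic Maurer--Cartan elements of $M$ and $M'$ are gauge equivalent. In particular, the twisted $\IBL$ algebras are homotopy equivalent.
\end{thm}

For $n\ge4$ the only components of $\fm^\ana$ are the tree part $\fm_{1,0}$ and the one-loop part $\fm_{2,0}$. Our second result confirms Naef's suggestion for $\fm^\ana$. Let $\RR$ be the degree zero homology of Chen's model of $M$, which is the completed real group algebra of $\pi_1M$~\cite{Ch}. Put $\RR^e=\RR\hat\otimes\RR^{\rm op}$ and $|\RR|=\RR/(\R+[\RR,\RR])$.

\begin{thm}\label{thm:torsion-intro}
Let $n\ge4$. Homotopy transfer gives a quasi-isomorphism from a twisted complex $H\otimes\RR^e$ to the cochains of $M$ with local coefficients $\RR^e$. The image of $\fm^\ana_{2,0}$ in $|\RR|\hat\otimes|\RR|$, normalized as in \S\ref{ss:words}, is minus the logarithm of its torsion.
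\end{thm}

Torsion is in general only a simple homotopy invariant. Here, however, $\pi_1M$ acts through torsion-free nilpotent groups, whose Whitehead groups vanish. This is why Theorem~\ref{thm:main} can hold in spite of~\cite{Na,Su}.

Finally we return to the comparison with algebra. Let $\fm^\KS$ be the Kontsevich--Soibelman element of~\cite{CHV}, which consists of the tree part alone. In~\cite[\S6.3]{CHV} it is conjectured that $\fm^\ana$ and $\fm^\KS$ always have homotopy equivalent twists, and it is asked whether they are gauge equivalent. Both fail.

\begin{thm}\label{thm:comparison}
(a) If $H^1=0$ and $n\ge3$, then $\fm^\ana$ is gauge equivalent to the pushforward Maurer--Cartan element of any differential Poincar\'e duality model of $\Om$.

(b) There is a $4$-manifold with the oriented real homotopy type of $S^1\times S^3$ for which $\dIBL^{\fm^\ana}(H)$ is not $\IBL$ homotopy equivalent to $\dIBL^{\fm^\KS}(H)$, nor to the analytic structure of $S^1\times S^3$.
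\end{thm}

\begin{rem}
The tree-level argument in \S\ref{ss:connections} is essentially known; it goes back to Chen~\cite{Ch}, Stasheff~\cite{St} and Hamilton--Lazarev~\cite{HaL}. Theorem~\ref{thm:torsion} below is a formal analogue of the Cheeger--M\"uller theorem. Its proof uses Morse theory, as do~\cite{BZ,Fu}, together with Kontsevich's involution on hidden faces~\cite{Ko2}. Dimension three, where all loop orders occur, needs a separate argument. It is based on the locality of propagators, in the spirit of Kuperberg and Thurston~\cite{KT}.
\end{rem}

\section{The analytic construction}

\subsection{Cyclic words and gauge equivalence}\label{ss:words}

Fix a homogeneous basis $(e_i)$ of $H$ containing $e_0=1$ and the top class of integral $1$. Let $x^i$ be dual variables of degree $1-\deg e_i$, and put $a=\sum e_ix^i$. The variable dual to the top class is called $z$. The variables other than $x^0$ and $z$ are called \emph{middle}.

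Let $\OO$ be the algebra of noncommutative power series in the $x^i$. Let $\bO\subset\OO$ be the subalgebra of series without $x^0$, and $L\subset\bO$ the completed free Lie algebra on the same variables. Both live in degrees $\le0$. Tensor products are completed by word length, and signs follow the Koszul rule. For an augmented algebra $S$ we put $S^e=S\otimes S^{\rm op}$ and $|S|=S/(\R+[S,S])$. The dual cyclic bar complex of $H$ is $|\OO|$.

{\bf Bracket and cobracket. }
For a graded vector space $E$ and $X\in E\otimes\OO$, the \emph{Jacobian} $\sJ X\colon H\otimes\OO^e\to E\otimes\OO^e$ is the $\OO^e$-linear map sending $e_j$ to the sum, over all occurrences of $x^j$ in $X$, of the word to its left tensored with the word to its right. It satisfies the chain rule. The \emph{divergence} of a derivation $\theta$ of $\OO$ is
\[
 \Div\theta=\Str\sJ(\theta a)\in|\OO|\otimes|\OO|.
\]
Cyclic differentiation $h\mapsto\theta_h$ identifies series of cyclic words with the derivations annihilating $\omega=\int_Ma^2\in\OO$; see~\cite{Ko1}. In these terms the defining formulas of $\dIBL(H)$ in~\cite[\S10]{CFL} say that $\fp_{2,1,0}(h,\cdot)=\theta_h$, and that $\fp_{1,2,0}(h)$ is a fixed nonzero multiple of $\Div\theta_h$.

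{\bf Gauge equivalence. }
Maurer--Cartan elements of $\dIBL(H)$ are those of the following differential graded Lie algebra $\fg$. Its $(\ell,g)$-component, for $\ell\ge1$ and $g\ge0$, is the $\ell$-th graded symmetric power of $|\OO|$ shifted by $3-n$. The Lie bracket extends $\fp_{2,1,0}$ as a biderivation. The differential $\fd$ applies $\fp_{1,2,0}$ to one factor, or applies $\fp_{2,1,0}$ to two factors and raises $g$.

Put $\chi=2-2g-\ell$. The $(\ell,g)$-component of an element of $\fg^j$ has degree
\begin{equation}\label{eq:degree}
 (3-n)\chi+j-1
\end{equation}
in the variables. A term with $s$ letters has \emph{weight} $s-2\chi$, and only positive weights are admitted. Weight is additive under the bracket and preserved by $\fd$, and each weight space is finite dimensional.

Two Maurer--Cartan elements are \emph{gauge equivalent} if they are joined by a solution of
\begin{equation}\label{eq:gauge}
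 \dot\fm_t=[\fb_t,\fm_t]-\fd\fb_t,\qquad \fb_t\in\fg^0 .
\end{equation}
Equivalently, they lie in one orbit of $\exp\fg^0$. Theorem~\ref{thm:CV} is proved in~\cite{CV1} by producing such paths, and it is shown there that they yield gauge equivalences in the sense of~\cite{CFL}.

We identify the $(2,0)$-component of $\fg$ with the symmetric or antisymmetric part of $|\OO|\otimes|\OO|$, scaled so that $\fd h=\Div\theta_h$ for $h\in\fg^0$ of type $(1,0)$. If $\theta$ is the derivation of $\fm_{1,0}$, the $(2,0)$-component of the Maurer--Cartan equation then reads
\begin{equation}\label{eq:MC20}
 \theta\fm_{2,0}=\Div\theta .
\end{equation}

\begin{lem}\label{lem:closed}
If $\fm$ and $\fm'$ are gauge equivalent modulo weights $>r$ for every $r$, then they are gauge equivalent.
\end{lem}

\begin{proof}
Modulo weights $>r$ the gauge group is a unipotent algebraic group. The set $X_r$ of its elements carrying $\fm$ to $\fm'$ is a coset of a stabilizer, hence of a connected closed subgroup. The images in $X_r$ of the $X_s$, $s\ge r$, form a decreasing sequence of such cosets, which becomes constant for dimension reasons. So the inverse limit of the $X_r$ is nonempty.
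\end{proof}

\subsection{Propagators and graphs}\label{ss:propagators}

Let $\Bl$ be the oriented real blow-up of $M\times M$ along the diagonal. An operator $Q$ on $\Om$ of degree $-1$ is \emph{admissible} if $(Q\alpha)(x)=\int_y\QQ(x,y)\alpha(y)$ for a smooth $(n-1)$-form $\QQ$ on $\Bl$. For a smoothing operator $K$, the equation $[d,Q]=1-K$ means that $d\QQ$ is the kernel of $K$ and that $\QQ$ has integral $1$ over the boundary spheres, both up to signs depending only on $n$.

Choose a space $\HH\subset\Om$ of closed representatives of $H$. Let $\iota\colon H\to\Om$ be the inclusion and $\pi\colon\Om\to H$ its adjoint for the intersection pairing. A \emph{propagator} is an admissible $P$ which is graded symmetric for this pairing and satisfies $[d,P]=1-\iota\pi$. (This is the negative of the operator in~\cite{CHV}.) It is \emph{special} if $P^2$, $P\iota$ and $\pi P$ vanish. Propagators exist, and each gives rise to the special propagator
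\begin{equation}\label{eq:special}
 P_2\,d\,P_2,\qquad P_2=(1-\iota\pi)P(1-\iota\pi);
\end{equation}
see~\cite[\S5.1]{CHV}.

For special $P$, the component $\fm^\ana_{\ell,g}$ is a sum over connected trivalent ribbon graphs of genus $g$ with $\ell$ boundary components, each meeting at least one leg. One places the kernel $\PP$ on the edges and elements of $\HH$ on the legs, and integrates over the positions of the vertices. The weight of a term is its number of vertices. By~\cite[\S5.3]{CHV}, the variable $x^0$ occurs only in the graph with one vertex. Hence by~\eqref{eq:degree}, for $n\ge4$ only $\fm^\ana_{1,0}$ and $\fm^\ana_{2,0}$ can be nonzero, and the latter involves only variables of degree $0$.

\subsection{Formal connections}\label{ss:connections}

Let $n\ge3$, and let $\mathcal A$ be a nonnegatively graded unital commutative DGA with cohomology $H$. A \emph{formal connection} on $\mathcal A$ is a pair $(\p,A)$. Here $\p$ is a differential on $L$ which raises word length, and $A\in\mathcal A\otimes L$ has degree $1$, has linear part representing $\bar a=a-x^0$, and satisfies
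\[
 (d+\p)A+A^2=0 .
\]
An element $g\in\exp(\mathcal A\otimes L)^0$ acts by $g\cdot A=gAg^{-1}-((d+\p)g)g^{-1}$. We write $A\sim g\cdot A$.

Any contraction $(\iota,\pi,P)$ of $\mathcal A$ onto $H$ defines a formal connection by Chen's recursion~\cite{Ch}
\begin{equation}\label{eq:chen}
 A=\iota\bar a-P(A^2),\qquad \p\bar a=-\pi(A^2).
\end{equation}
Put $A_+=x^0+A$, and extend $\p$ to $\OO$ by $\p_+x^0=-(x^0)^2$ and $\p_+=\p-[x^0,\cdot]$ on $\bO$. On cyclic words without $x^0$ we have $\p_+=\p$.

If $P$ is a special propagator, then $(\p_+,A_+)$ solves~\eqref{eq:chen} with $a$ in place of $\bar a$. So $\p_+$ is the transferred $\mathrm A_\infty$ structure, and by~\cite[\S6.2]{CHV} it is the derivation of $\fm^\ana_{1,0}$. Moreover, the image of $P$ is orthogonal to itself and to $\HH$. Integrating the second equation in~\eqref{eq:chen} therefore gives
\begin{equation}\label{eq:top}
 \p z=\pm\bar\omega,\qquad \bar\omega=\textstyle\int_M\bar a^2 ,
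\end{equation}
with a sign depending only on $n$. Note that $\bar\omega$ is a nondegenerate quadratic Lie element in the middle variables, and that $\omega=\bar\omega\pm[x^0,z]$.

Call an automorphism of $L$ \emph{unipotent} if its linear part is the identity.

\begin{lem}\label{lem:unique}
For two formal connections $(\p,A)$, $(\p',A')$ on $\mathcal A$ there is a unipotent automorphism $\Phi$ with $\Phi\p'=\p\Phi$ and $\Phi A'\sim A$.
\end{lem}

\begin{proof}
Suppose that $A,A'$ agree in word lengths $<k$, and that the same holds for the values of $\p,\p'$ on generators. Denote components of length $k$ by a subscript. The two flatness equations give $d(A_k-A'_k)+(\p_k-\p'_k)A_1=0$. Since $A_1$ represents $\bar a$, we get $\p_k=\p'_k$, and $A_k-A_k'$ is closed.

Thus $A_k-A_k'=\theta A_1+d\gamma$, where $\gamma$ has length $k$ and $\theta$ is a derivation of degree $0$ sending generators to length $k$. For $k=1$ we have $\theta=0$. Replacing $(\p',A')$ by $(e^\theta\p'e^{-\theta},\,e^{-\gamma}\cdot e^\theta A')$ achieves agreement in length $k$. These corrections converge.
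\end{proof}

\begin{lem}\label{lem:symplectic}
Let $\p,\p'$ satisfy~\eqref{eq:top}, and let $\Phi_0$ be unipotent with $\Phi_0\p'=\p\Phi_0$. Then there is $h\in\fg^0$ of type $(1,0)$, not involving $x^0$, such that $\Phi=e^{\theta_h}$ fixes $x^0$, preserves $L$, and satisfies $\Phi\p'_+=\p_+\Phi$. If $\Phi_0A'\sim A$ for formal connections $(\p,A)$ and $(\p',A')$, then also $\Phi A'\sim A$.
\end{lem}

\begin{proof}
Suppose that $\Phi_0z=z+r+(\text{longer terms})$ with $r$ of length $k\ge2$. For degree reasons $z$ occurs at most once in each monomial of $r$. By the Jacobi identity we can therefore write $r=\sum[r_j,x^j]$ with middle variables $x^j$. Since $\bar\omega$ is nondegenerate, there is a derivation $\xi$ of degree $-1$, sending generators to length $k-1$, with $\xi z=0$ and $\xi\p z=-r$. The derivation $[\p,\xi]$ commutes with $\p$ and raises length by at least $k-1$. Hence $e^{[\p,\xi]}\Phi_0$ fixes $z$ up to terms of length $>k$.

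For a formal connection $(\p,A)$, applying $\xi$ to the flatness equation gives $[\p,\xi]A=(d+\p+\ad A)(\xi A)$. So the path $e^{t[\p,\xi]}A$ is tangent to the gauge action, and $e^{[\p,\xi]}A\sim A$.

Iterating, we obtain $\Phi$ with $\Phi z=z$, and thus $\Phi\bar\omega=\bar\omega$ by~\eqref{eq:top}. Set $\Phi x^0=x^0$. Then $\log\Phi$ annihilates $\omega$, so it equals $\theta_h$ for a series $h$ of words of length $\ge3$. Finally, $\theta_hz=0$ says that $h$ does not involve $x^0$.
\end{proof}

\section{Wheels and torsion}

In this section $n\ge2$. Let $R=\R\oplus I$ be a finite dimensional algebra with $I$ a nilpotent ideal, and let $\fl\subset I$ be a Lie subalgebra. Put $G=\exp\fl$. All traces and supertraces take values in
\[
 |R|_\fl=R/(\R+\fl+[R,R]).
\]
We consider $A\in\Om^1\otimes\fl$ with $dA+A^2=0$, and the complex of right $R$-modules $\Om_A=(\Om\otimes R,d+A)$.

\subsection{Torsion}

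The formula $g\mapsto\tr\log(\bar g^{-1}g)$, where $\bar g$ is the reduction of a matrix $g$ modulo $I$, defines a homomorphism $K_1(R)\to|R|_\fl$. For a quasi-isomorphism $\psi$ of finite based free $R$-complexes, let $\tau(\psi)\in|R|_\fl$ be the image of its Whitehead torsion~\cite{Mi1}. It depends only on the homotopy class of $\psi$, is additive under composition, and is insensitive to real changes of basis. Our sign is such that $\tau(\psi)=\Str\log\psi$ if $\psi$ is an isomorphism which is the identity modulo $I$.

Choose a finite based free $\Z\pi_1M$-complex $C$ together with a homotopy equivalence to the smooth singular chains of the universal cover. Let $\rho\colon\pi_1M\to G$ be the holonomy of $A$. Integration in flat trivializations gives a quasi-isomorphism $\int\colon\Om_A\to\mathrm{Hom}_{\Z\pi_1M}(C,R)$. For a quasi-isomorphism $\phi$ from a finite based free complex to $\Om_A$ we define
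\[
 \tau_M(\phi)=\tau\bigl({\textstyle\int}\circ\,\phi\bigr).
\]

\begin{lem}\label{lem:Wh}
The element $\tau_M(\phi)$ does not depend on $C$ or on the base point. It is unchanged when $\phi$ is composed with a gauge transformation $M\to G$, or with the pullback along a smooth homotopy equivalence.
\end{lem}

\begin{proof}
The group $\rho(\pi_1M)\subset G$ is finitely generated, torsion-free and nilpotent. Its Whitehead group therefore vanishes by Farrell and Hsiang~\cite{FH}. So the image of $K_1(\Z\pi_1M)$ in $K_1(R)$ is generated by $-1$ and elements of $G$, and these map to zero in $|R|_\fl$. Two choices of $C$ are related by a homotopy equivalence over $\Z\pi_1M$, which proves independence of $C$. A homotopy equivalence of manifolds carries one choice of $C$ to another. Gauge transformations and changes of base point multiply the bases by elements of $G$.
\end{proof}

\subsection{Finite models and wheels}

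A \emph{finite model} $(F,\iota,\pi,Q)$ consists of a finite dimensional complex $F$, a quasi-isomorphism $\iota\colon F\to\Om$, a chain map $\pi\colon\Om\to F$ given by integration against smooth forms, and an admissible operator $Q$ with $[d,Q]=1-\iota\pi$. We impose no symmetry or side conditions. Put
\[
 \iota_A=(1+QA)^{-1}\iota,\qquad B=\pi A\iota_A .
\]
By the homological perturbation lemma, $F_A=(F\otimes R,d+B)$ is a complex and $\iota_A\colon F_A\to\Om_A$ is a chain map. It is a quasi-isomorphism because it is one modulo $I$.

For $k\ge2$ and $R$-valued forms $\alpha_i$ we define the \emph{wheel}
\[
 \Str(Q\alpha_1\cdots Q\alpha_k)=\pm\tr\int_{M^k}\QQ(x_k,x_1)\alpha_1(x_1)\QQ(x_1,x_2)\cdots\alpha_k(x_k).
\]
The sign is the one for which this formula computes the supertrace when $Q$ is smoothing. The integrand extends smoothly to the compactified configuration space $C_k(M)$ of~\cite{AS}, so the integral converges absolutely. By Fubini's theorem wheels are graded cyclically invariant, and they agree with ordinary supertraces as soon as one of the operators is smoothing. We set
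\[
 w(Q,A)=\sum_{k\ge2}\frac{(-1)^{k-1}}k\Str(QA)^k .
\]

\begin{thm}\label{thm:torsion}
For every finite model and every $A$ as above, $w(Q,A)=-\tau_M(\iota_A)$.
\end{thm}

Put $\mathcal T=w(Q,A)+\tau_M(\iota_A)$. We first show that $\mathcal T$ depends only on the gauge class of $A$, and then compute it in one model.

\subsection{Independence of the model}

A \emph{family} consists of a fixed complex $F$ and data $\boldsymbol\iota,\boldsymbol\pi,\bQ,\bA$ given by smooth forms on $[0,1]\times M$ and $[0,1]\times\Bl$. They are required to satisfy the above identities for the total differential. The preceding formulas then define $\boldsymbol\iota_{\bA}=\phi_t+dt\,\sigma_t$ and $\mathbf B=B_t+dt\,b_t$, where $\phi_t$ and $B_t$ belong to the model at time $t$.

\begin{lem}\label{lem:stokes}
In a family, $\frac d{dt}w(Q_t,A_t)=-\Str b_t$.
\end{lem}

\begin{proof}
We apply Stokes' theorem on the fibres of $[0,1]\times C_k(M)$ to the integrand of $\frac1k\Str(\bQ\bA)^k$. The boundary faces correspond to subsets $S\subset\Z/k$ of at least two colliding points. The space of infinitesimal configurations of $S$ has dimension $n(|S|-1)-1$.

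(i) Let $k\ge3$ and let $S$ be a pair of neighbours. Integration over the sphere replaces the $\bQ$ between them by the identity.

(ii) Let $S$ be any other proper subset. It spans $e\le|S|-1$ edges of the wheel, and the integrand depends on the infinitesimal configuration only through their $e$ directions. Since $e(n-1)<n(|S|-1)-1$, the integral over this face vanishes.

(iii) Let $S=\Z/k$ with $k\ge3$. Describe an infinitesimal configuration by its edge vectors $u_1,\dots,u_k$, which have sum zero. Up to sign the integrand is $\nu(u_1)\cdots\nu(u_k)\tr\bA^k$, where $\nu$ is the boundary value of the kernel of $\bQ$. Exchanging $u_1$ and $u_2$ is a diffeomorphism of the face off a null set. It multiplies the orientation by $(-1)^n$ and the integrand by $(-1)^{n-1}$. So the integral vanishes. No symmetry of $\nu$ is needed, because all edges of the wheel point the same way.

(iv) For $k=2$ the only face carries the factor $\tr\bA^2=0$.

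Put $v_1=0$ and $v_k=\Str(\bQ\bA^2(\bQ\bA)^{k-1})$ for $k\ge2$. The faces (i) contribute $v_{k-1}$. Differentiating the factors $\bA$ contributes $v_k$, by flatness. Differentiating the kernels replaces one $\bQ$ by $-\boldsymbol\iota\boldsymbol\pi$. In agreement with the Leibniz rule $[d,\bQ\bA]=(1-\boldsymbol\iota\boldsymbol\pi)\bA+\bQ\bA^2$, we get
\[
 d_t\,\tfrac1k\Str(\bQ\bA)^k=v_{k-1}+v_k-\Str\bigl(\boldsymbol\pi\bA(\bQ\bA)^{k-1}\boldsymbol\iota\bigr).
\]
In the alternating sum the $v_k$ cancel. The missing term $\Str(\boldsymbol\pi\bA\boldsymbol\iota)$ lies in $\tr\fl=0$. Hence $d_tw=-\Str\mathbf B=-dt\,\Str b_t$.
\end{proof}

\begin{lem}\label{lem:family}
The element $\mathcal T$ is constant in families.
\end{lem}

\begin{proof}
Write $\bA=A_t+dt\,\epsilon_t$, and solve $\dot\psi=-b\psi$ and $\dot g=-\epsilon g$ with initial values $1$. By flatness, $\psi_t$ is an isomorphism from the complex $F_A$ at time $0$ to that at time $t$, and $g_t\colon M\to G$ is a gauge transformation from $A_0$ to $A_t$. The $dt$-component of the chain map equation for $\boldsymbol\iota_{\bA}$ says that $\dot\phi+\epsilon\phi-\phi b$ is the boundary of $\sigma$. So the homotopy class of $g_t^{-1}\phi_t\psi_t$ is constant.

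By Lemma~\ref{lem:Wh}, $\tau_M(\phi_t)+\Str\log\psi_t$ is constant. Thus $\frac d{dt}\tau_M(\phi_t)=\Str b_t$, which cancels the derivative in Lemma~\ref{lem:stokes}.
\end{proof}

\begin{prop}\label{prop:indep}
The element $\mathcal T$ is independent of the finite model and invariant under gauge transformations $M\to G$.
\end{prop}

\begin{proof}
A gauge transformation $e^\gamma$ gives the family $\bA=e^{t\gamma}\cdot A$. It remains to compare models.

{\em Step 1: reduction to $F=H$.} Split $F=H\oplus E\oplus dE$, with inclusion $i$ of $H$ and projection $r$ onto it. Let $\kappa$ be the inverse of $d\colon E\to dE$, extended by zero. Then $(H,\iota i,r\pi,Q')$ with $Q'=Q+\iota\kappa\pi$ is a finite model, and
\[
 1+Q'A=(1+QA)(1+\iota_A\kappa\pi A).
\]
Modulo commutators, the logarithm of a product is the sum of the logarithms. The linear term $\Str(\iota\kappa\pi A)$ lies in $\tr\fl=0$. Hence
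\[
 w(Q',A)=w(Q,A)+\Str\log(1+\kappa B).
\]

The new map into $\Om_A$ is $\iota_A\circ i_B$, where $i_B=(1+\kappa B)^{-1}i$. Extend $i_B$ by $c\mapsto c$ and $dc\mapsto(d+B)c$ for $c\in E$. This gives an isomorphism of complexes from $H_A\oplus\bigl((E\oplus dE)\otimes R,d\bigr)$ to $F_A$. It is triangular for the flag $E\subset E\oplus H\subset F$. Its diagonal blocks are $1$, $1$, and on $dE$ the conjugate by $d$ of $(1+\kappa B)|_E$. Since $d$ is odd, $\tau(i_B)=-\Str\log(1+\kappa B)$. So $\mathcal T$ is unchanged.

{\em Step 2: models with $F=H$.} Consider two such models, with $\iota_0$ and $\iota_1$ inducing the identity on cohomology. The closed forms defining $\iota_0,\pi_0$ are cohomologous to those defining $\iota_1,\pi_1$. They therefore extend to closed forms $\boldsymbol\iota,\boldsymbol\pi$ on $[0,1]\times M$. Integrating the kernel of $\boldsymbol\iota\boldsymbol\pi$ in the $t$-direction extends $Q_0$ to a family. So we may assume that the two models have the same $\iota$ and $\pi$.

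Now $\QQ_1-\QQ_0$ is closed and has zero integral over the boundary spheres. We use the exact sequence $H^{n-1}(M\times M)\to H^{n-1}(\Bl)\to H^0(M)$ and the K\"unneth formula. They show that $\QQ_1-\QQ_0$ is the sum of an exact form $d\lambda$ and the kernel of $\iota c\pi$, for some $c\colon H\to H$ of degree $-1$. The first summand is realized by the family $\QQ_0+d(t\lambda)$. The second is realized by the family with $\bQ=Q+t\,\iota c\pi$, $\boldsymbol\iota=\iota-dt\,\iota c$ and $\boldsymbol\pi=\pi$. Lemma~\ref{lem:family} concludes the proof.
\end{proof}

\subsection{A Morse model}

Choose a self-indexing Morse function $\varphi$, and a metric which is Euclidean in Morse charts and has Morse--Smale gradient. Let $W^+_p$ and $W^-_p$ be the ascending and descending manifolds of a critical point $p$.

We use the following results of Harvey and Lawson~\cite[Theorems 2.3, 4.1, 4.2]{HL}. The currents $[W_p^+]$ span a subcomplex $F$ of the complex of currents, and its inclusion is a quasi-isomorphism. There is a continuous operator $T$ from forms to currents with
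\[
 [d,T]=1-\Pi,\qquad \Pi\alpha=\sum_p\Bigl(\int_{W_p^-}\alpha\Bigr)[W_p^+].
\]
It is the time integral of pullbacks along the downward flow. Hence it preserves the property of being supported in $\{\varphi\ge c\}$.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Let $U$ be a union of disjoint small open round balls $U_p\subset\{|\varphi-\varphi(p)|<\frac14\}$ around the critical points. By Proposition~\ref{prop:indep} we may assume that $A$ vanishes on $U$, and it suffices to find one model with $\mathcal T=0$.

{\em Step 1: a local parametrix pointing upwards.} There is an $(n-1)$-form $\nu$ on the unit sphere bundle with the following properties. It has fibre integral $1$, and $d\nu$ is a pullback from $M$. Outside a compact subset of $U$ it is supported on directions $u$ with $d\varphi(u)\ge\frac12|d\varphi|$.

To construct it, take a Thom form $\nu_1$ of the section $\nabla\varphi/|\nabla\varphi|$ away from the critical points, and the normalized volume form $\nu_0$ of the fibre over $U_p$. Over $U_p\setminus\{p\}$ the Gysin sequence gives $\nu_1-\nu_0=\beta+d\mu$ with $\beta$ a closed pullback. Interpolate by $\nu_0+\zeta\beta+d(\zeta\mu)$, where $\zeta$ is a cutoff function on the base.

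In polar coordinates $x=\exp_y(ru)$, multiply $\pm\nu(y,u)$ by a function of $r$ which is $1$ near $0$ and vanishes for $r\ge\varepsilon$. This is the kernel of an admissible $Q_0$ with $[d,Q_0]=1-K$ and $K$ smoothing. For small $\varepsilon$, the kernels of $Q_0$ and $K$ are supported in
\begin{equation}\label{eq:support}
 \{(x,y)\mid\varphi(x)\ge\varphi(y)\}\cup(U\times U).
\end{equation}

Choose $0<\eta<\frac14$ such that $\overline{W_p^+}\cap\{\varphi\le\varphi(p)+3\eta\}\subset U_p$ for all $p$. Take $\varepsilon$ so small that $\varphi$ varies by less than $\eta$ over distance $\varepsilon$. We also require that the $\varepsilon$-neighbourhood of $\overline{W_p^+}$ lies in $U_p\cup\{\varphi\ge\varphi(p)+2\eta\}$, and that it misses $\overline{W_q^-}$ for every other critical point $q$ of the same index.

{\em Step 2: the model.} Put
\[
 \iota=K|_F,\qquad \pi=\Pi K,\qquad Q=Q_0+KQ_0+KTK .
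\]
The last two summands of $Q$ are smoothing, and $[d,Q]=1-K\Pi K$. Since $K$ is homotopic to the identity on currents, $\iota$ is a quasi-isomorphism. So this is a finite model.

Let $\alpha$ be supported in $\{\varphi\ge c\}\setminus U$. By~\eqref{eq:support}, $Q_0\alpha$, $K\alpha$ and $TK\alpha$ are supported in $\{\varphi\ge c\}$. Using~\eqref{eq:support} once more, we get
\begin{equation}\label{eq:upward}
 \supp Q\alpha\subset\{\varphi\ge c\}\cup\bigl(U\cap\{\varphi\ge c-\eta\}\bigr).
\end{equation}

{\em Step 3: the wheels vanish.} The integrand of $\Str(QA)^k$ vanishes unless all $x_i$ lie outside $\overline U$. By~\eqref{eq:upward} it then vanishes unless $\varphi(x_1)\ge\dots\ge\varphi(x_k)\ge\varphi(x_1)$. For $k\ge2$ this is a null set. Hence $w(Q,A)=0$.

{\em Step 4: the torsion vanishes.} Put $M_j=\{\varphi\le j+\frac12\}$, and let $\widetilde M_j$ be its preimage in the universal cover. Take for $C$ the handle complex $C_j=H_j(\widetilde M_j,\widetilde M_{j-1})$, based by lifts of the descending discs. We use its standard filtration preserving equivalence to singular chains, which induces the identity on these relative homology groups.

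Let $p$ have index $j$, and write $p$ also for the generator $[W_p^+]$ of $F$. The form $A\iota(p)$ is supported in $\{\varphi\ge j+2\eta\}\setminus U$. By~\eqref{eq:upward} and induction, so is $A(QA)^k\iota(p)$ for all $k$. Hence $\iota_A(p)=\iota(p)$ on $\{\varphi\le j\}$, and $\iota_A(p)$ vanishes on $M_{j-1}$. Its differential in $\Om_A$ is a combination of the $\iota_A(p')$ with $p'$ of index $j+1$, which vanish on $M_j$.

So $\iota_A(p)$ is a cocycle of the pair $(M_j,M_{j-1})$. Its value on the basis element $q\in C_j$ is therefore the twisted integral of $\iota(p)$ over the descending disc of $q$. For $q\ne p$ this is zero. For $q=p$ the integrand is supported in $U_p$, where $A=0$, and is the restriction of a Thom form of $W_p^+$. Thus $\int\circ\,\iota_A$ is a diagonal matrix with entries in $\pm G$, and $\tau_M(\iota_A)=0$.
\end{proof}

\section{Homotopy invariance}

\subsection{The one-loop term}

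Let $n\ge4$. Fix a special propagator $P$, with formal connection $(\p,A)$ given by~\eqref{eq:chen}. The $1$-form part $A^{(1)}$ of $A$ has coefficients in $\bO{}^{\,0}$. Put
\[
 \sA=A^{(1)}\otimes1-1\otimes A^{(1)},\qquad W=w(P,\sA)\in|\bO{}^{\,0}|\otimes|\bO{}^{\,0}| .
\]
Thus $\sA$ is the degree zero coefficient part of $\ad A_+$, acting on a free bimodule. Differentiating~\eqref{eq:chen} gives
\begin{equation}\label{eq:jacobian}
 \sJ A_+=(1+P\ad A_+)^{-1}\iota,\qquad \sJ(\p_+a)=-\pi\,(\ad A_+)\,\sJ A_+ .
\end{equation}

The next lemma is the only place where the sign conventions for graphs with loops enter.

\begin{lem}\label{lem:oneloop}
We have $\fm^\ana_{2,0}=W$.
\end{lem}

\begin{proof}
A graph of type $(2,0)$ is a cycle of $k\ge2$ vertices. At each of them a planar binary tree, possibly a single leg, is attached on one of the two sides. Summing over the trees at a vertex and integrating out their vertices inserts $A^{(1)}\otimes1$ or $1\otimes A^{(1)}$, according to the side. Rotations of the cycle account for the factor $1/k$. Terms without a leg on one side are zero in $|\OO|\otimes|\OO|$. So $\fm^\ana_{2,0}$ and $W$ are sums of the same integrals.

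It remains to compare coefficients. In~\cite{CFL,CV1} the Maurer--Cartan equation holds graph by graph: the term in which an edge of the cycle carries $\iota\pi$ instead of $P$ cancels the cobracket of the tree obtained by cutting that edge. This determines the coefficient of a one-loop graph, including its sign, from those of the trees. Now repeat the computation of Lemma~\ref{lem:stokes} with $\p_+$ in place of $d_t$. By~\eqref{eq:jacobian} it gives
\[
 \p_+w(P,\ad A_+)=-\Str\bigl(\pi\,(\ad A_+)\,\sJ A_+\bigr)=\Div\p_+ ,
\]
by exactly this cancellation. This is equation~\eqref{eq:MC20}, so the coefficients agree.
\end{proof}

Let $\RR=H^0(\bO,\p)$. Sending the variables of nonzero degree to $0$ defines a DGA morphism $(\OO,\p_+)\to(\RR,0)$. Over $\RR^e$ the form $\sA$ is flat, and by~\eqref{eq:jacobian} the Jacobian $\sJ A_+$ becomes the map $\iota_\sA$ of the finite model $(H,\iota,\pi,P)$.

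Let $\mathfrak i$ be the augmentation ideal of $\RR$. We apply Theorem~\ref{thm:torsion} to the algebras $R=(\RR/\mathfrak i^N)^e$, with $\fl$ the image of $\mathfrak i\otimes1+1\otimes\mathfrak i$. The inverse limit of the spaces $|R|_\fl$ is $|\RR|\otimes|\RR|$. This proves the following result, which is Theorem~\ref{thm:torsion-intro}.

\begin{cor}\label{cor:oneloop}
The image of $\fm^\ana_{2,0}$ in $|\RR|\otimes|\RR|$ is $-\tau_M(\sJ A_+)$.\qed
\end{cor}

\subsection{Dimension at least four}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n\ge4$]
We may assume that $f$ is smooth. Primes denote the objects belonging to $M'$. Then $(\p',f^*A')$ is a formal connection on $\Om$. Since $f^*$ preserves the intersection pairing, $\p$ and $\p'$ satisfy~\eqref{eq:top} with the same $\bar\omega$. Lemmas~\ref{lem:unique} and~\ref{lem:symplectic} provide $h$, $\Phi=e^{\theta_h}$ and $g$ with
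\[
 \Phi\p'_+=\p_+\Phi,\qquad A_+=g\cdot X,\qquad X=\Phi f^*A'_+ .
\]
In particular, $\Phi$ identifies $\RR'$ with $\RR$.

{\em Step 1: comparison of torsions.} Let $\delta$ be the universal derivation of $\OO$, so that $\sJ Y$ is the matrix of $\delta Y$. Then
\[
 \delta A_+=g\,(\delta X)\,g^{-1}-(d+\p_++\ad A_+)(\delta g\,g^{-1}).
\]
Reduce coefficients to $\RR^e$. By~\eqref{eq:jacobian}, the operator in the last term becomes the differential in the complex of maps $H_\sA\to\Om_\sA$. With the chain rule we obtain a chain homotopy
\[
 \sJ A_+\simeq(g_0\otimes g_0^{-1})\circ f^*\circ\Phi(\sJ A'_+)\circ\sJ(\Phi a),
\]
where $g_0$ is the $0$-form part of $g$. The first factor is a gauge transformation with values in $\exp\fl$. The last is an isomorphism of finite complexes. Lemma~\ref{lem:Wh} and Corollary~\ref{cor:oneloop} give
\begin{equation}\label{eq:transform}
 W=\Phi W'-\Str\log\sJ(\Phi a)\qquad\text{in }|\RR|\otimes|\RR| .
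\end{equation}

{\em Step 2: the gauge action.} Consider $\fb=h+\beta\in\fg^0$ with $\beta$ of type $(2,0)$ and not involving $x^0$. Terms without $x^0$ form a subalgebra of $\fg$, which is preserved by $\fd$ and by the bracket with the terms of $\fm^\ana$ containing $x^0$. So the flow~\eqref{eq:gauge} creates no new terms containing $x^0$. By~\eqref{eq:degree} it then creates no components with $\chi<0$. It reduces to
\[
 \dot\fm_{1,0}=\theta_h\fm_{1,0},\qquad \dot\fm_{2,0}=\theta_h\fm_{2,0}-\Div\theta_h\pm\p_t\beta,
\]
where $\p_t$ is the derivation of $\fm_{1,0}$ at time $t$.

First take $\beta=0$ and start at the element of $M'$. By the chain rule, $j_t=\Str\log\sJ(e^{t\theta_h}a)$ satisfies $j_{s+t}=j_s+e^{s\theta_h}j_t$. Hence $\frac d{dt}j_t=\Div\theta_h+\theta_hj_t$, and the solution is $\fm_{2,0}(t)=e^{t\theta_h}W'-j_t$. At $t=1$ the tree part is that of $M$. By~\eqref{eq:transform} the one-loop part has the same image in $|\RR|\otimes|\RR|$ as $W$.

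Since $\bO$ lives in degrees $\le0$, we have $|\RR|\otimes|\RR|=H^0(|\bO|\otimes|\bO|,\p)$. So the remaining difference is $\p\beta$ for some $\beta$ of degree $-1$. After symmetrizing or antisymmetrizing, $\beta$ lies in $\fg^0$. The flow of $\pm\beta$ removes the difference and changes nothing else.
\end{proof}

\subsection{Dimension at most three}

For $n\le2$ every homotopy equivalence is homotopic to a diffeomorphism, so Theorem~\ref{thm:main} follows from Theorem~\ref{thm:CV}. Let $n=3$. We show that summands which are real homology spheres are invisible.

\begin{lem}\label{lem:graft}
Let $c\colon M\to N$ be a smooth map of $3$-manifolds and $U\subset N$ an open ball such that $V=c^{-1}(U)$ is acyclic over $\R$. Suppose that $c$ is an orientation preserving diffeomorphism over the complement of a compact subset of $U$. Then for each propagator $P$ on $N$ with harmonic subspace $\HH$ there is a propagator $P_M$ on $M$ with harmonic subspace $c^*\HH$ such that $P_Mc^*\alpha=c^*P\alpha$ whenever $\alpha$ vanishes on $U$.
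\end{lem}

\begin{proof}
The map $c^*$ is an isometry on cohomology. So the kernel $\mathcal K$ of the projection onto $c^*\HH$ is the pullback of the corresponding kernel on $N$. Let $X\subset\Bl$ be the part over $V\times V$. The form $(c\times c)^*\PP$ is smooth outside a compact subset of $X$, and there it is a primitive of $\pm\mathcal K$. Cut it off to a smooth form $\lambda$ on $\Bl$. Then $\pm\mathcal K-d\lambda$ is closed and compactly supported in $X$. By Lefschetz duality and excision,
\[
 H^3_c(X)\cong H_3(X,\p X)\cong H_3(V\times V,\text{diagonal})=0 .
\]
So we can correct $\lambda$ inside $X$ to a primitive of $\pm\mathcal K$, and then symmetrize it. Its integral over the boundary spheres is constant because its differential is smooth on $M\times M$, and it has the right value outside $V$. This is the kernel of $P_M$.
\end{proof}

\begin{prop}\label{prop:sum}
Let $M=N\#\Sigma$ with $\Sigma$ a real homology $3$-sphere, and identify cohomologies by the collapse map $c\colon M\to N$. Then the analytic Maurer--Cartan elements of $M$ and $N$ are gauge equivalent.
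\end{prop}

\begin{proof}
Fix $r\ge1$ and put $m=2r+1$. Choose concentric open balls $U_0\supset\dots\supset U_m$ in $N$ with $\overline U_{j+1}\subset U_j$, such that $c$ is a diffeomorphism over the complement of a compact subset of $U_m$. Choose $\HH$ so that its forms of positive degree vanish on $U_0$. Let $E_j$ be the subcomplex of forms whose restriction to $U_j$ is a constant function. The map $c^*$ identifies it with the analogous subcomplex for $V_j=c^{-1}(U_j)$. We have $\HH\subset E_0\subset E_1\subset\cdots$.

{\em Step 1: adapted propagators.} Let $c_j\colon N\to N$ be the identity outside a compact subset of $U_j$, map $U_j$ to itself, and collapse $U_{j+1}$ to a point. Then $c_j^*$ is the identity on $E_j$ and has image in $E_{j+1}$. Apply Lemma~\ref{lem:graft} successively to $c_0,\dots,c_{m-1}$. The step for $c_j$ replaces $P|_{E_j}$ by $c_j^*P|_{E_j}$. It thus achieves $P(E_j)\subset E_{j+1}$ and keeps the earlier inclusions. A last application, to $c$, gives a propagator on $M$ which agrees with the one on $N$ on $E_m$.

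Now pass to special propagators by~\eqref{eq:special}. They map $E_j$ to $E_{j+2}$ and agree on $E_{m-1}$. Keep only the balls with even index, and renumber. We have obtained special propagators with
\[
 P(E_j)\subset E_{j+1}\quad(j<r),\qquad P_M=P_N\ \text{ on }E_r .
\]
The first condition says that on $V_{j+1}\times(M\setminus\overline V_j)$ the kernel is a pullback from the second factor. The second implies that $c$ identifies the kernels on $(M\setminus\overline V_r)^2$.

{\em Step 2: comparison of graphs.} The graph with one vertex gives the triple product on both manifolds. Consider a graph with $2\le k\le r+1$ vertices. Its legs carry forms of positive degree, so the integrand vanishes unless all vertices with legs lie outside $V_0$. There is at least one such vertex.

Suppose that another vertex lies in $V_r$. Then one of the $r$ shells $V_j\setminus V_{j+1}$ contains no vertex. Let $S$ be the set of vertices in $V_{j+1}$. Off a null set, the only factors with differentials in the variables of $S$ are the $e$ edges with both ends in $S$. The graph is connected and trivalent, so $2e<3|S|$. Hence the integrand vanishes.

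The same argument applies on $N$. Both integrals therefore reduce to configurations in $M\setminus\overline V_r\cong N\setminus\overline U_r$, where the integrands agree. So the two elements coincide in weights $\le r+1$. As $r$ is arbitrary, Theorem~\ref{thm:CV} and Lemma~\ref{lem:closed} finish the proof.
\end{proof}

We need two facts about $3$-manifolds $N,N'$. First, an isomorphism $\pi_1N\to\pi_1N'$ which matches the images of the fundamental classes in group homology is induced by an orientation preserving homotopy equivalence~\cite{Sw,He}. Second, if these groups are torsion-free, then such an equivalence induces the same outer isomorphism as an orientation preserving homeomorphism. This is proved in~\cite{KL} from geometrization. The homeomorphism can be smoothed.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n=3$]
Write $M=N\#\Sigma$, where $\Sigma$ collects the prime summands with finite fundamental group, and likewise $M'=N'\#\Sigma'$. Let $c,c'$ be the collapse maps. Then $\Sigma$ is a real homology sphere. The group $\pi_1N$ is torsion-free, and it is the quotient of $\pi_1M$ by the subgroup generated by the elements of finite order. So $f$ induces an isomorphism $\pi_1N\to\pi_1N'$, which matches the fundamental classes.

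It is realized by an orientation preserving diffeomorphism $f_0\colon N\to N'$. The maps $c'\circ f$ and $f_0\circ c$ have degree one and agree on $H^1$. By Poincar\'e duality they agree on all of real cohomology. Now apply Proposition~\ref{prop:sum} to $M$ and $M'$, and Theorem~\ref{thm:CV} to $f_0$.
\end{proof}

\section{Comparison with the algebraic construction}

\subsection{Vanishing first cohomology}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}(a)]
Let $\mathcal M$ be a differential Poincar\'e duality model of $\Om$ with a special propagator. We identify its cohomology with $H$ along a zigzag of orientation preserving quasi-isomorphisms. Since $H^1=0$ and $n\ge3$, both the pushforward element of $\mathcal M$ and $\fm^\ana$ consist of their tree parts, and these are the transferred structures~\cite[\S\S4.1, 5.3, 6.2]{CHV}. The corresponding differentials $\p'$ and $\p$ satisfy~\eqref{eq:top}.

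Choose a formal connection on each algebra of the zigzag, and apply Lemma~\ref{lem:unique} at each arrow. This gives a unipotent automorphism intertwining $\p'$ and $\p$. Let $h$ be given by Lemma~\ref{lem:symplectic}. The element $\fd h$ has degree $0$ in the variables of $\bO$. These all have negative degree, so $\fd h=0$. Hence the flow of $h$ is a gauge equivalence between the two elements.
\end{proof}

\subsection{A mapping torus}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}(b)]
Let $Y\in SL_3(\Z)$ be a matrix without eigenvalue $1$, and put $p(t)=\det(1-tY)$. Let $M$ be the mapping torus of $Y$ acting on $T^3$. Let $\alpha$ be the angular form of the base, and $\beta$ the invariant volume form of the fibre. The span $\HH$ of $1,\alpha,\beta,\alpha\beta$ is a quasi-isomorphic subalgebra of $\Om$. So $M$ has the oriented real homotopy type of $S^1\times S^3$.

The dual variables $x^0,x,y,z$ have degrees $1,0,-2,-3$. Since $\HH$ is a subalgebra, $A=\iota\bar a$ and the tree part is the triple product. We have $\RR=\bO{}^{\,0}=\R[[x]]$ and $\RR^e=\R[[x_1,x_2]]$. Moreover $\sA=u\alpha$ with $u=x_1-x_2$.

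{\em The one-loop term.} We compute the torsion of $\iota_\sA$ over $\R((u))$, where both complexes are acyclic. The differential of $H_\sA$ is $1\mapsto u\alpha$, $\beta\mapsto u\alpha\beta$, and has trivial torsion. The torsion of a mapping torus is the alternating product of the determinants of $1-tY^*$ on the cohomology of the fibre~\cite{Mi2}, here with $t=e^{\pm u}$. Degrees $0$ and $3$ cancel, and $\det(1-tY^{-1})=-t^3p(1/t)$. Corollary~\ref{cor:oneloop} gives
\[
 \fm^\ana_{2,0}=\pm\Lambda(x_1-x_2),\qquad \Lambda(u)=\log\frac{p(e^u)}{p(e^{-u})},
\]
modulo series in $x_1$ alone or in $x_2$ alone. For $S^1\times S^3$ the same computation gives $0$, so that $\fm^\ana(S^1\times S^3)=\fm^\KS(M)$.

The odd series $\Lambda$ is not linear. Otherwise $p(e^u)=e^{\lambda u}p(e^{-u})$ for all real $u$ and some $\lambda\in\R$. This is impossible for large $u$, where the left side is negative and the right side positive.

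{\em The cobracket on homology.} Both twists have the differential $\p_+$. The cyclic cohomology of an augmented algebra is the sum of those of $\R$ and of the augmentation ideal~\cite[\S2.2]{Lo}. The first summand lives in positive degrees. So every class of degree $-2$ is represented by a cyclic word $h=q(x)y$ with $q=\sum q_kx^k$. Up to a common sign,
\[
 \theta_hx=q(x),\qquad \theta_hy=-\sum_kq_k\sum_{i+j=k-1}x^iyx^j .
\]
As $\alpha$ and $\beta$ are both odd, the two contributions to $\Div\theta_h$ cancel. Hence the cobracket for $\fm^\KS$ vanishes on the homology in degree $-2$.

For $\fm^\ana$, the twisted cobracket of $h$ is a nonzero multiple of $\theta_h\fm^\ana_{2,0}-\Div\theta_h$. For the cocycle $h=xy$ this is $\pm u\Lambda'(u)$. It contains a power $(x_1-x_2)^m$ with $m\ge3$, so it is nonzero in $|\RR|\otimes|\RR|$. The projection from $|\OO|\otimes|\OO|$ to this space kills boundaries. So the cobracket is nonzero on the homology in degree $-2$.

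An $\IBL$ homotopy equivalence induces a degree preserving isomorphism on homology which intertwines the cobrackets. Therefore none exists.
\end{proof}

\end{document}
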